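\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\prf}{\noindent{\it Proof:} }
\newcommand{\qed}{\hspace*{\fill}\hbox{$\square$}\medskip}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Aut}{{\rm Aut}}
\renewcommand{\div}{{\rm div}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cX}{{\cal X}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{\bf Infinitely Many Indecomposable Motivic Cohomology Classes on Elliptic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
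\maketitle

\begin{abstract}
We prove Beilinson's Hodge-$\cD$-conjecture for $CH^2(X,1)$ on every non-isotrivial complex elliptic surface that contains infinitely many rational curves. If the Picard number is not maximal, we show that the indecomposable part of this group has infinite rank. There is no genericity assumption and no bound on the geometric genus. As a consequence, infinite rank occurs on a dense subset of the moduli space of Jacobian elliptic surfaces over $\P^1$ for each $p_g\ge 2$, and on smooth surfaces in $\P^3$ over $\Qbar$ of each degree $d\ge 5$.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective surface over $\C$. The weight two part of $K_1(X)\otimes\Q$ is given by Bloch's higher Chow group $CH^2(X,1)$ \cite{Bl}. Products of divisors and constants form its decomposable part, and we write
$$I(X):={\rm Coker}\big(\Pic(X)\otimes\C^*\to CH^2(X,1)\big)\otimes\Q$$
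for the space of {\it indecomposable} classes. Beilinson's real regulator
$$r:CH^2(X,1)\otimes\R\longrightarrow H^{1,1}(X,\R)$$
maps the decomposable part onto $\NS(X)\otimes\R$. The {\it Hodge-$\cD$-conjecture} for $X$ is the statement that $r$ is surjective. For surfaces defined over $\Qbar$, Beilinson's conjectures on $L$-values predict this surjectivity. They also predict that $I(X)$ has infinite dimension as soon as the Picard number $\rho(X)$ is smaller than $h^{1,1}(X)$. See \cite{Be} and \cite{Ja}.

Over $\C$ some hypothesis is needed: M\"uller-Stach \cite{MS} deduced from Nori's connectivity theorem that on a very general surface of degree at least $5$ in $\P^3$ the regulator takes only decomposable values. The positive results are concentrated on two kinds of surfaces. The first has trivial canonical bundle. Here Collino \cite{Col} and Oliva and Voisin \cite{Voi1} proved infinite generation in very general cases, and Chen and Lewis \cite{CL} proved the Hodge-$\cD$-conjecture for general K3 and abelian surfaces. The second kind is modular, as in the work of Beilinson \cite{Be}, Flach \cite{Fla} and Mildenhall \cite{Mil}; see also \cite{Sa2}. For surfaces not derived from these two kinds, the constructions known to me produce finitely many independent classes on each surface. This applies to elliptic surfaces (\cite{Sa1}, \cite{As1}, \cite{As2}) and to surfaces of general type (\cite{MS}, \cite{Sas}, \cite{NS}).

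The aim of this paper is to prove both predictions for a large class of surfaces of arbitrary geometric genus, and for every member of that class. Our cycles are of the type used in \cite{MS} on quartics containing a line: they join rational curves to elliptic fibres on which two marked points differ by torsion. The new step is to use all such fibres of one fixed surface together. Their regulators are the values of a single smooth function on a dense subset of the base, and this function can be studied without deforming $X$.

The paper is organized as follows. Chapter 2 collects the facts about higher Chow groups that we need. In chapter 3 we construct the cycles and find the function that interpolates their regulators. In chapter 4 we show that this function is never constant, because otherwise the monodromy would preserve a binary quadratic form. In chapter 5 we combine this with the equidistribution theorem of DeMarco and Mavraki \cite{DM1} and obtain:

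\begin{theorem}\label{main} {\bf (MAIN THEOREM)}\\
Let $X$ be a smooth projective surface over $\C$ with a genus one fibration whose $j$-invariant is not constant. Assume that $X$ contains infinitely many rational curves. {\bf Then:}\\
(a) The Hodge-$\cD$-conjecture holds for $X$.\\
(b) If $\rho(X)<h^{1,1}(X)$, the space $I(X)$ has infinite dimension over $\Q$.
\end{theorem}

The assumption on rational curves holds for every Jacobian elliptic surface over $\P^1$ of positive Mordell-Weil rank. By \cite{BT} it also holds for the very general quartic containing a line, so (b) confirms the infinite generation suggested in \cite{MS}. The following variant reaches surfaces of general type.

\medskip\noindent
{\bf VARIANT:} {\it Let $Y$ be a smooth projective surface with dominant rational maps to surfaces $X_1,\dots,X_k$ as in the main theorem.\\
(a) If $H^2(Y,\Q)$ is spanned by divisor classes and pullbacks from the $X_i$, then the Hodge-$\cD$-conjecture holds for $Y$.\\
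(b) If $\rho(X_i)<h^{1,1}(X_i)$ for some $i$, then $I(Y)$ has infinite dimension.}

\medskip
Chapter 6 contains four applications.

\medskip\noindent
{\bf Example 1:} Infinite rank is a dense condition for elliptic surfaces.

\begin{theorem}\label{dense}
Fix $p_g\ge 2$. In the moduli space of Jacobian elliptic surfaces over $\P^1$ of geometric genus $p_g$, the surfaces that satisfy the Hodge-$\cD$-conjecture and have $\dim I(X)=\infty$ are dense in the classical topology.
\end{theorem}

\noindent
{\bf Example 2:} The classes need not come from any surface with $p_g=1$.

\begin{theorem}\label{simple}
Let $p\ge 13$ be a prime and let $X$ be the elliptic surface
$$y^2=x^3-t^p(x-1).$$
The transcendental part of $H^2(X,\Q)$ is a simple Hodge structure of rank $p-1$ with $h^{2,0}=\lfloor p/4\rfloor-\lfloor p/6\rfloor$. The Hodge-$\cD$-conjecture holds for $X$, and $\dim I(X)=\infty$.
\end{theorem}

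\noindent
{\bf Example 3:} Special surfaces in $\P^3$ can be very far from the generic behaviour found in \cite{MS}.

\begin{theorem}\label{hyp}
For every $d\ge 5$ there are smooth surfaces $Y\subset\P^3$ of degree $d$, defined over $\Qbar$, with $\dim I(Y)=\infty$.
\end{theorem}

\noindent
{\bf Example 4:} The regulator is surjective on families of Horikawa surfaces.

\begin{theorem}\label{hor}
For every even $p_g\ge 4$ there are minimal surfaces of general type with $K^2=2p_g-4$ that satisfy the Hodge-$\cD$-conjecture, namely the general members of the families in section \ref{sechor}.
\end{theorem}

In chapter 7 we answer a question of \cite{MS} about the Shioda quintic and say what the method leaves open.

\section{Higher Chow Groups and Regulators}

\subsection{The Real Regulator}

A class in $CH^2(X,1)$ is represented by a finite sum $Z=\sum Z_i\otimes f_i$, where $Z_i\subset X$ is an irreducible curve, $f_i\in\C(Z_i)^*$, and $\sum\div(f_i)=0$ on $X$. For a smooth closed real $(1,1)$-form $\eta$ on $X$ put
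$$\langle Z,\eta\rangle:=\sum_i\int_{Z_i}\log|f_i|^2\cdot\eta .$$
This number depends only on the classes of $Z$ and $\eta$. Up to a fixed nonzero factor it is the cup product of $r(Z)$ and $[\eta]$; see \cite{Be}, \cite{Lev1} and \cite{MS}.

We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For a smooth function $\psi$ and a nonzero rational function $f$ on a smooth projective curve $C$, the Poincar\'e-Lelong formula reads
\begin{equation}\label{PL}
\int_C\log|f|^2\cdot dd^c\psi=\sum_{x\in C}{\rm ord}_x(f)\,\psi(x).
\end{equation}

Let $T^{1,1}(X)$ be the orthogonal complement of $\NS(X)$ in $H^{1,1}(X,\R)$. It has dimension $h^{1,1}(X)-\rho(X)$, and the cup product is negative definite on it. Since $\langle D\otimes a,\eta\rangle=\log|a|^2\,(D\cdot\eta)$ for $a\in\C^*$, we get a pairing
$$I(X)\times T^{1,1}(X)\longrightarrow\R .$$
The Hodge-$\cD$-conjecture for $X$ says precisely that no nonzero class in $T^{1,1}(X)$ pairs to zero with all of $I(X)$.

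\subsection{Functorial Properties}\label{facts}

We use the following standard facts (\cite{Bl}, \cite{Be}, \cite{Lev2}).

\smallskip\noindent
(1) By the blow-up formula, $I(X)$, $T^{1,1}(X)$ and their pairing are birational invariants.

\smallskip\noindent
(2) A generically finite morphism $\nu:X'\to X$ induces maps $\nu^*$ and $\nu_*$ on $I$ and on $T^{1,1}$. They satisfy $\nu_*\nu^*=\deg\nu$ and
$$\langle\nu_*Z',\eta\rangle=\langle Z',\nu^*\eta\rangle,\qquad
\langle\nu^*Z,\eta'\rangle=\langle Z,\nu_*\eta'\rangle .$$
In particular $\nu^*$ is injective on both spaces. By (1) the same holds for dominant rational maps.

\smallskip\noindent
(3) If $X$ is defined over a subfield $K\subset\C$, then $\Aut(\C/K)$ acts linearly on $I(X)$ by conjugating curves and functions.

\smallskip\noindent
(4) Let $\cX$ be smooth and projective over a discrete valuation ring, with generic fibre $\cX_L$ and special fibre $X_0$. Multiplication by a uniformizer, followed by the boundary map of the localization sequence, defines (up to sign) a specialization homomorphism
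$$CH^2(\cX_L,1)\longrightarrow CH^2(X_0,1).$$
It commutes with proper push-forward and preserves decomposable classes. On a class that extends over $\cX$ it is restriction to $X_0$.

\section{Cycles from Torsion Values}

In this chapter and the next, $\pi:X\to\P^1$ is an elliptic surface with nonconstant $j$-invariant, zero section $O$, and a section $P$ of infinite order. We do not assume that $X$ is relatively minimal. Let $B\subset\A^1$ be a nonempty Zariski open set over which $\pi$ is smooth, and put $X_B=\pi^{-1}(B)$. The set of {\it torsion values} of $P$ is
$$\Sigma:=\{t\in B\mid P(t)\hbox{ is a torsion point of }X_t\}.$$

\subsection{Construction}

Let $t,s\in\Sigma$, and choose $N\ge 1$ that kills $P(t)$ and $P(s)$. There are rational functions $f_t$ on $X_t$ and $f_s$ on $X_s$ with
$$\div(f_t)=N\big(P(t)-O(t)\big),\qquad \div(f_s)=N\big(P(s)-O(s)\big).$$
Since the base is $\P^1$, it carries a function $g$ with divisor $(t)-(s)$. We regard $g$ as a function on each of the curves $P$ and $O$. The divisors of the four terms in
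$$P\otimes g^N+O\otimes g^{-N}+X_t\otimes f_t^{-1}+X_s\otimes f_s$$
add up to zero. We define $Z_{t,s}\in I(X)$ to be $1/N$ times the class of this cycle. It does not depend on $N$ or on the scaling of the functions.

\subsection{Computation of the Regulator}

Let $\eta$ be a smooth closed real $(1,1)$-form with class in $T^{1,1}(X)$. Its integral over each fibre is zero. Hence there is a unique smooth real function $\varphi$ on $X_B$ with
$$\varphi\circ O=0\qquad\hbox{and}\qquad
\eta|_{X_t}=dd^c(\varphi|_{X_t})\quad\hbox{for all }t\in B.$$
(It is smooth because the Green operator of $X_t$ depends smoothly on $t$.) Put
$$\eta_0:=\eta-dd^c\varphi-\pi^*O^*\eta .$$
This is a closed real $(1,1)$-form on $X_B$ whose restrictions to the fibres and to the zero section vanish. We call it the {\it normalization} of $\eta$.

\begin{proposition}\label{reg}
There is a smooth function $\lambda_\eta:B\to\R$ such that $dd^c\lambda_\eta=P^*\eta_0$ and
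$$\langle Z_{t,s},\eta\rangle=\lambda_\eta(t)-\lambda_\eta(s)\qquad\hbox{for all }t,s\in\Sigma .$$
\end{proposition}

\prf The form $P^*\eta-O^*\eta$ has integral zero on $\P^1$, so it equals $dd^c\psi$ for a smooth real function $\psi$ on $\P^1$. Put $\lambda_\eta=\psi-\varphi\circ P$. Then $dd^c\lambda_\eta=P^*\eta_0$ by the definition of $\eta_0$. By (\ref{PL}), the two sections together contribute $\psi(t)-\psi(s)$ to $\langle Z_{t,s},\eta\rangle$. The fibre $X_t$ contributes $-\varphi(P(t))$, and the fibre $X_s$ contributes $\varphi(P(s))$. \qed

\section{Non-Vanishing of the Regulator}

\subsection{Betti Coordinates}

Let $\tilde B$ be the universal cover of $B$, with a global holomorphic coordinate $t$. The pullback of $X_B$ to $\tilde B$ is $(\tilde B\times\C)/(\Z+\tau\Z)$, where $\tau$ is a nonconstant holomorphic map from $\tilde B$ to the upper half plane. Write the fibre coordinate as $z=x+\tau y$ with $x,y$ real. The {\it Betti coordinates} $(x,y)$ identify this pullback with $\tilde B\times\R^2/\Z^2$. We put
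$$w:=\tau-\bar\tau,\qquad \theta:=dx+\tau\,dy=dz-y\,d\tau .$$
The forms $dt$ and $\theta$ are a basis of the $(1,0)$-forms at each point, and
\begin{equation}\label{theta}
d\theta=\tau'\,dt\wedge dy,\qquad w\,dy=\theta-\bar\theta .
\end{equation}

A deck transformation acts on $\tau$ through a matrix $\left(\begin{smallmatrix}k&l\\ m&n\end{smallmatrix}\right)\in SL_2(\Z)$ and sends $z$ to $z/J$, where $J=m\tau+n$. It preserves the foliation by the leaves $(x,y)={\rm const}$. Therefore it acts by
\begin{equation}\label{deck}
\theta\mapsto J^{-1}\theta,\qquad w\mapsto |J|^{-2}w,\qquad d\tau\mapsto J^{-2}d\tau .
\end{equation}
Since $j$ is not constant, these matrices form a subgroup $\Gamma$ of finite index in $SL_2(\Z)$. In particular $\Gamma$ contains nontrivial upper and lower unipotent matrices.

The section $P$ is given by a holomorphic function $z_P=x_P+\tau y_P$ on $\tilde B$. We have $P^*\theta=b\,dt$ with the real analytic function $b=z_P'-y_P\tau'$. Differentiating $wy_P=z_P-\bar z_P$ gives $w\,\partial_{\bar t}\,y_P=-\bar b$, and hence
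\begin{equation}\label{eqb}
w\,\partial_{\bar t}\,b=\tau'\,\bar b .
\end{equation}
Since $\theta\wedge\bar\theta=-w\,dx\wedge dy$, we also have
\begin{equation}\label{betti}
dx_P\wedge dy_P=-\frac{|b|^2}{w}\,dt\wedge d\bar t .
\end{equation}
The next lemma is well known; see \cite{CDMZ} and the references there.

\begin{lemma}\label{torsdense}
The function $b$ is nonzero on a dense open subset of $\tilde B$, and $\Sigma$ is dense in $B$.
\end{lemma}

\prf If $b$ vanished identically, then $(x_P,y_P)$ would be a constant point of $\R^2/\Z^2$ fixed by the monodromy. A point fixed by nontrivial upper and lower unipotent matrices is torsion, so $P$ would have finite order. Thus the real analytic function $b$ has nowhere dense zero set. By (\ref{betti}), the map $(x_P,y_P)$ is a local diffeomorphism outside this set. So the preimage of $\Q^2$ is dense. \qed

\subsection{Normalized Forms}

\begin{lemma}\label{normal}
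There is a smooth function $a:\tilde B\to\C$ such that
$$\eta_0=a\,dt\wedge\bar\theta+\bar a\,d\bar t\wedge\theta ,$$
and it satisfies
\begin{equation}\label{eqa}
w\,\partial_{\bar t}\,a=a\,\overline{\tau'}-\bar a\,\tau' .
\end{equation}
\end{lemma}

\prf The form $\eta_0$ is real, of type $(1,1)$, and zero on the fibres. So
$$\eta_0=a\,dt\wedge\bar\theta+\bar a\,d\bar t\wedge\theta+ic\,dt\wedge d\bar t$$
with smooth functions $a$ and $c$ on $\tilde B\times\R^2/\Z^2$. Let $d_v$ be the differential in the variables $x,y$. We decompose the equation $d\eta_0=0$ according to the differentials of the base that occur.

The terms containing $dt$ but not $d\bar t$ give $d_va\wedge\bar\theta=0$. Thus $a$ is antiholomorphic on each compact fibre, so it depends only on $t$. By (\ref{theta}), the terms containing $dt\wedge d\bar t$ then give
$$-(\partial_{\bar t}a)\,\bar\theta+(\partial_t\bar a)\,\theta
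+(\bar a\,\tau'-a\,\overline{\tau'})\,dy=-i\,d_vc .$$
On each fibre the left side is translation invariant and the right side is exact, so both vanish. Hence $c$ depends only on $t$. Since $O^*\eta_0=0$ and $O^*\theta=0$, we get $c=0$. Substituting $dy=(\theta-\bar\theta)/w$ on the left side and taking the coefficient of $\bar\theta$ gives (\ref{eqa}). \qed

\subsection{A Section Detects the Class}

\begin{theorem}\label{key}
If the class of $\eta$ in $T^{1,1}(X)$ is not zero, then $P^*\eta_0$ does not vanish identically. In particular $\lambda_\eta$ is not constant.
\end{theorem}

A related statement, comparing the Betti measures of real linear combinations of sections, was proved by DeMarco and Mavraki \cite{DM2}. Here we need transcendental classes.

\medskip
\prf Assume that $P^*\eta_0=0$. By Lemma \ref{normal} we have $P^*\eta_0=(a\bar b-\bar ab)\,dt\wedge d\bar t$, so
\begin{equation}\label{real}
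a\bar b=\bar ab .
\end{equation}
Put $Q:=wab$. Equations (\ref{eqb}), (\ref{eqa}) and (\ref{real}) give
$$\partial_{\bar t}\,Q=-\overline{\tau'}ab+(a\,\overline{\tau'}-\bar a\,\tau')\,b+a\,\tau'\bar b
=\tau'(a\bar b-\bar ab)=0 .$$
So $Q$ is holomorphic on $\tilde B$.

\smallskip\noindent
{\it Claim:} $Q$ vanishes identically.

\smallskip\noindent
The claim implies the theorem. Indeed, it gives $a=0$ by Lemma \ref{torsdense}, and so $\eta_0=0$. Then $\eta=dd^c\varphi+\pi^*O^*\eta$ on $X_B$, and this form is exact because $H^2(B,\R)=0$. By the Gysin sequence, $[\eta]$ is a combination of classes of components of $X\setminus X_B$. Hence it lies in $T^{1,1}(X)\cap(\NS(X)\otimes\R)=0$.

To prove the claim, suppose that $Q\not\equiv 0$ and consider the nonzero meromorphic function
$$\Phi:=\frac{i\,(\tau')^2}{Q}=\frac{i\,(d\tau)^2}{w\,(a\,dt)(b\,dt)}$$
on $\tilde B$. The form $\eta_0$ and the section $P$ are defined over $B$. So by (\ref{deck}) a deck transformation multiplies $a\,dt$ by $\bar J$ and $b\,dt$ by $J^{-1}$. It therefore acts on $\Phi$ by
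\begin{equation}\label{weight}
\Phi\mapsto J^{-2}\Phi .
\end{equation}

We now show that $\Phi$ is a polynomial in $\tau$ of degree at most $2$. Choose a small disc on which $Q$ has no zero and $\tau$ is a coordinate. The equations above hold in any holomorphic coordinate, so on this disc we may take $t=\tau$. Put $\varepsilon=\bar b/b$. By (\ref{real}) it also equals $\bar a/a$. Since $\bar w=-w$, we get
\begin{equation}\label{eps}
\Phi/\bar\Phi=-\bar Q/Q=\varepsilon^2 .
\end{equation}
Hence $\log\varepsilon=\log\bar b-\log b$ is harmonic. On the other hand, (\ref{eqb}) and its complex conjugate say that
$$\partial_{\bar\tau}\log b=\frac{\varepsilon}{w},\qquad
\partial_\tau\log\bar b=-\frac{1}{\varepsilon w}.$$
Computing the derivatives of $\varepsilon$ from (\ref{eps}), we obtain
\begin{align*}
0=-\partial_\tau\partial_{\bar\tau}\log\varepsilon
&=\partial_\tau\Big(\frac{\varepsilon}{w}\Big)+\partial_{\bar\tau}\Big(\frac{1}{\varepsilon w}\Big)\\
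&=\frac{\varepsilon}{w}\Big(\frac{\Phi'}{2\Phi}-\frac1w\Big)
+\frac{1}{\varepsilon w}\Big(\frac{\overline{\Phi'}}{2\bar\Phi}+\frac1w\Big).
\end{align*}
Multiply by $\varepsilon\bar\Phi w^2$ and use $\varepsilon^2\bar\Phi=\Phi$. The result is
$$\tfrac12(\tau-\bar\tau)\big(\Phi'+\overline{\Phi'}\big)=\Phi-\bar\Phi .$$
Applying $\partial_\tau\partial_{\bar\tau}$ to this identity gives $\Phi''=\overline{\Phi''}$. A real valued holomorphic function is constant. Thus $\Phi=q(\tau)$ on the disc, for a nonzero polynomial $q$ of degree at most $2$. By analytic continuation this holds on all of $\tilde B$.

Now (\ref{weight}) says that
$$(m\tau+n)^2\,q\Big(\frac{k\tau+l}{m\tau+n}\Big)=q(\tau)$$
for every matrix in $\Gamma$. A nontrivial upper unipotent matrix shows that $q$ is constant. A nontrivial lower unipotent matrix then shows that $q=0$. This contradiction proves the claim. \qed

\section{Proof of the Main Theorem}

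\subsection{Auxiliary Results}

We quote two results. The first is \cite[Corollary 1.2]{DM1}, together with the description of the limit measure in \cite[\S 3]{CDMZ}.

\begin{theorem}\label{equi}
Assume that $\pi$, $O$, $P$ and $B$ of chapter 3 are defined over a number field $K\subset\C$. Let $t_1,t_2,\dots$ be distinct torsion values. Then the uniform probability measures on the orbits ${\rm Gal}(\Qbar/K)\cdot t_n$ converge weakly on $\P^1(\C)$ to a measure $\mu$. On $B$ it is a positive multiple of $dx_P\wedge dy_P$.
\end{theorem}

By (\ref{betti}) and Lemma \ref{torsdense}, every nonempty open subset of $B$ has positive measure for $\mu$. The second result is due to Andr\'e \cite{An}; see also \cite[Theorem 1.1]{MP}.

\begin{theorem}\label{andre}
In a smooth projective family over an irreducible variety $S$ over $\Qbar$, there is a point of $S(\Qbar)$ whose fibre has the same Picard number as the geometric generic fibre.
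\end{theorem}

We also use that the modular curve $X_1(n)$ has positive genus for $n>12$. So a torsion section of a non-isotrivial elliptic surface over $\P^1$ has order at most $12$. The following reduction is a standard argument with multisections; compare \cite{BT}.

\begin{lemma}\label{cover}
Let $X$ be as in Theorem \ref{main}. There is a generically finite morphism $\nu:X'\to X$, where $X'\to\P^1$ is an elliptic surface with nonconstant $j$-invariant, a zero section, and a section of infinite order.
\end{lemma}

\prf Only finitely many rational curves lie in fibres, so infinitely many are horizontal. Let $E$ be the generic fibre, and fix a divisor $D$ of degree $e>0$ on $E$. The map $\iota:E\to{\rm Jac}(E)$, $x\mapsto ex-D$, is finite. So only finitely many closed points of $E$ map to torsion points of order at most $12$.

Choose a horizontal rational curve $C$ whose generic point is not one of these. It defines a point $x_C\in E(\C(C))$. Since $\C(C)$ is a rational function field, $\iota(x_C)$ must have infinite order. Over $\C(C)$ the curve $E$ has a rational point, so it is isomorphic to its Jacobian. Take for $X'$ a smooth projective model of $E\otimes\C(C)$ on which the maps to $X$ and to the normalization of $C$ are morphisms. \qed

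From now on the notation of chapters 3 and 4 refers to $X'$. For $\eta$ with class in $T^{1,1}(X)$ we write $\lambda=\lambda_{\nu^*\eta}$. Proposition \ref{reg} gives
\begin{equation}\label{push}
\langle\nu_*Z_{t,s},\eta\rangle=\lambda(t)-\lambda(s)\qquad\hbox{for all }t,s\in\Sigma .
\end{equation}
If $[\eta]\ne 0$, then $[\nu^*\eta]\neq 0$, and $\lambda$ is not constant by Theorem \ref{key}.

\subsection{Surjectivity of the Regulator}

Let $[\eta]\in T^{1,1}(X)$ be nonzero. The function $\lambda$ is continuous and not constant, and $\Sigma$ is dense. So $\lambda(t)\ne\lambda(s)$ for some $t,s\in\Sigma$. By (\ref{push}), $\eta$ pairs nontrivially with $I(X)$. This proves Theorem \ref{main}(a). \qed

\subsection{Infinite Rank}

Assume that $\rho(X)<h^{1,1}(X)$. We show that the subspace $V\subset I(X)$ spanned by the classes $\nu_*Z_{t,s}$ has infinite dimension.

\medskip\noindent
{\bf Step 1: all data are defined over a number field $K$.}
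Then the torsion values are algebraic, and $\sigma(\nu_*Z_{t,s})=\nu_*Z_{\sigma t,\sigma s}$ for $\sigma\in\Aut(\C/K)$.

Suppose that $V$ has finite dimension. It is then spanned by the classes $\nu_*Z_{t,s}$ with $t,s$ in a nonempty finite subset of $\Sigma$. Enlarge $K$ so that it contains this subset, and fix an element $s$ of it. Now $\Aut(\C/K)$ acts trivially on $V$. Hence $\nu_*Z_{\sigma t,s}=\nu_*Z_{t,s}$ for {\it every} $t\in\Sigma$ and every $\sigma$.

Choose a nonzero class $[\eta]\in T^{1,1}(X)$. By (\ref{push}), the function $\lambda$ is constant on each Galois orbit in $\Sigma$. Since $\lambda$ is not constant on $B$, there is a real number $c$ such that the open sets $\{\lambda<c\}$ and $\{\lambda>c\}$ are both nonempty. Both have positive measure for $\mu$. By Theorem \ref{equi}, some Galois orbit in $\Sigma$ meets both. This is a contradiction.

\medskip\noindent
{\bf Step 2: the general case.}
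Spread out $X$, $X'$, $\nu$, the fibration of $X'$, the open set $B$ and the sections $O,P$ over a smooth irreducible variety $S$ over $\Qbar$, with $\Qbar(S)\subset\C$. After shrinking $S$, the surfaces form smooth projective families, the fibration is smooth over the spread of $B$, and in each fibre $j$ is not constant and $nP\ne O$ for $1\le n\le 12$. Then $P$ has infinite order in each fibre.

By Theorem \ref{andre} there is a point $0\in S(\Qbar)$ with $\rho(X_0)=\rho(X)<h^{1,1}(X_0)$. Let $k\ge1$. By step 1, there are torsion values $t_0,\dots,t_k$ on the fibre over $0$ such that the classes $\nu_*Z_{t_i,t_0}$, $1\le i\le k$, are linearly independent in $I(X_0\otimes\C)$. We lift these classes to $X$.

Put $R=\Qbar[[u]]$. Sending local parameters at $0$ to algebraically independent power series without constant term gives an injective local homomorphism $\cO_{S,0}\to R$. Pull all data back to $R$. An algebraic closure $\Omega$ of the fraction field of $R$ has the cardinality of $\C$, so it is isomorphic to $\C$ over the countable field $\Qbar(S)$. Thus we may identify $X$ with the fibre over $\Omega$.

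Let $N$ kill all the points $P(t_i)$. Near each $t_i$, the equation $NP=O$ defines a Cartier divisor on $\P^1_R$. It does not contain the special fibre, so it is flat over $R$. After replacing $R$ by its integral closure in a finite extension, each $t_i$ therefore lifts to an $R$-point $\tilde t_i$ of this divisor.

The functions in the definition of $Z_{\tilde t_i,\tilde t_0}$ can be chosen over $R$ with exactly the prescribed horizontal divisors, because $\Pic(R)=0$. So these cycles extend over $R$ and specialize to the $Z_{t_i,t_0}$. A linear relation between the $\nu_*Z_{\tilde t_i,\tilde t_0}$ modulo decomposable classes would hold over a further finite extension. By section \ref{facts}(4), it would specialize to the same relation on $X_0$. Hence $\dim V\ge k$ for every $k$. This proves Theorem \ref{main}(b). \qed

\subsection{Proof of the Variant}

Let $\nu_i$ be the map from $Y$ to $X_i$. Part (b) holds because $\nu_i^*$ is injective on $I(X_i)$. For (a), suppose that $\eta\in T^{1,1}(Y)$ pairs to zero with $I(Y)$. Then $\nu_{i*}\eta$ pairs to zero with $I(X_i)$, so it vanishes by the main theorem. Thus $\eta$ is orthogonal to all pullbacks from the $X_i$ and to all divisor classes. Hence $\eta=0$. \qed

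\section{Examples}

We use the basic theory of elliptic surfaces as in \cite{Mir}. In particular, the torsion subgroup of the Mordell-Weil group injects into the component group of any additive fibre.

Let $\cM_\chi$ be the moduli space of Jacobian elliptic surfaces over $\P^1$ with $p_g=\chi-1$. It has dimension $10\chi-2$, and its members have $h^{1,1}=10\chi$. Kloosterman \cite[Theorem 1.1]{Kl} proved for $\chi\ge2$ that the surfaces with nonconstant $j$-invariant and $\rho\ge n$ form a countable union of subvarieties of dimension at most $10\chi-n$. For $n=10\chi$ this gives:

\medskip\noindent
$(*)$ {\it For $\chi\ge 2$, only countably many points of $\cM_\chi$ have nonconstant $j$-invariant and maximal Picard number.}

\subsection{Density in Moduli}

{\bf Proof of Theorem \ref{dense}:} Let $\chi=p_g+1\ge3$. Cox \cite{Cox} showed that the locus of positive Mordell-Weil rank has codimension $p_g$ in $\cM_\chi$, the largest codimension possible for a Noether-Lefschetz locus. By Green's density criterion \cite[\S 5.3.4]{Voi2}, the Noether-Lefschetz components of codimension $p_g$ are then dense in the classical topology. They have dimension $9\chi-1>0$.

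Restrict to the Zariski open set where all singular fibres are of type $I_1$. There $j$ is not constant, and $\rho>2$ means that there is a section of infinite order. By $(*)$, the union of these components stays dense when we remove the surfaces of maximal Picard number. The main theorem applies to all remaining points. \qed

\subsection{Surfaces with Simple Hodge Structure}

{\bf Proof of Theorem \ref{simple}:} The surface $X$ is the pullback under $s=t^p$ of the rational elliptic surface $y^2=x^3-s(x-1)$. The latter has $j=6912s/(4s-27)$, and its singular fibres are of types $II$, $I_1$ and $III^*$, at $s=0$, $27/4$ and $\infty$. The fibre of type $II$ excludes torsion, so $P=(1,1)$ has infinite order.

The surface $X$ has $p$ multiplicative and $2$ additive fibres. So the space $H^1(\P^1,R^1\pi_*\Q)$, which contains the transcendental cohomology, has dimension $p+2\cdot 2-4=p$. The group $\mu_p$ acts on $X$ by scaling $t$. Its invariants in this space come from the rational surface; they have dimension $1$ and are algebraic. The complement $T$ is a one-dimensional vector space over $\Q(\zeta_p)$. Write $T\otimes\Qbar=\bigoplus T_k$ as the sum of its eigenlines, with $k\in(\Z/p)^*$.

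Passing to minimal models at $0$ and $\infty$, one finds that the holomorphic $2$-forms have the basis
$$t^{k-1}\,dt\wedge\frac{dx}{y},\qquad k\in A:=\{k\in\Z\mid p/6<k<p/4\}.$$
The set $A$ is not empty for $p\ge13$. The Hodge classes in $T$ thus form a proper $\Q(\zeta_p)$-subspace, which must be zero. So $T$ is the transcendental cohomology, and
$$h^{1,1}(X)-\rho(X)=p-1-2|A|>0 .$$
Both parts of the main theorem apply.

It remains to show that $T$ is simple. Suppose that a Hodge endomorphism of $T$ has a nonzero component $T_k\to T_{nk}$ for one $k$. By Galois conjugation this holds for every $k$, so $nA=A$ modulo $p$. The sum of the elements of $A$ is $|A|(\min A+\max A)/2$, which is prime to $p$. Hence $n\equiv 1$. So the Hodge endomorphisms form the field $\Q(\zeta_p)$. As $T$ is polarizable, it is simple. \qed

\subsection{Hypersurfaces of Every Degree}

{\bf Proof of Theorem \ref{hyp}:} Write $d=2m+e$ with $e\in\{0,1\}$. For $c\in\C\setminus\{0,\pm1\}$ put
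$$G(s)=2cs^m-s^e+c^2 .$$
Let $Y_c\subset\P^3$ be the surface of degree $d$ with affine equation
$$x^d+y^d+G(xy)=z^{2m}.$$
The functions $s=xy$, $u=x^d$, $v=x^dz^m$ define a dominant rational map from $Y_c$ to the elliptic surface
$$X_c:\quad v^2=u^3+G(s)\,u^2+s^du$$
over the $s$-line. This surface has $\chi=\lceil d/4\rceil\ge2$ and the section
$$P=\big(s^e,\ s^e(s^m+c)\big).$$
Its $j$-invariant is $256(\kappa-3)^3/(\kappa-4)$ with $\kappa=G^2/s^d$, so it is not constant. We check three properties.

\smallskip\noindent
{\it (i) $Y_c$ is smooth for all but finitely many $c$.}
If $d$ is even, this is clear, because $c^2\ne1$ and the binary form $x^{2m}+2cx^my^m+y^{2m}$ has distinct roots.

Let $d$ be odd. On the plane at infinity, three of the partial derivatives are $dx^{d-1}$, $dy^{d-1}$ and $2c(xy)^m-z^{d-1}$. They have no common zero. At an affine singular point we have $z=0$ and $dx^d=dy^d=-sG'(s)$. Here $s\ne0$, since $G(0)\ne0$. It follows that
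$$dG(s)=2sG'(s)\qquad\hbox{and}\qquad G'(s)^2=d^2s^{d-2}.$$
For $c=0$ these two equations have no common solution. The second has degree $d-2$ in $s$, with leading coefficient independent of $c$. So their resultant is a nonzero polynomial in $c$.

\smallskip\noindent
{\it (ii) $P$ has infinite order.}
If $d$ is odd, the fibre of $X_c$ at $\infty$ has type $III$ or $III^*$. If $d$ is even, then $X_c$ and $P$ are pulled back under $s\mapsto s^m$ from a surface with a fibre of type $I_0^*$ at $\infty$. In each case the component group is killed by $2$. Since $P$ has $v\ne0$, it is not a torsion section.

\smallskip\noindent
{\it (iii) The fibrations $X_c$ fall into uncountably many isomorphism classes.}
The critical values of $j$ are invariants of the fibration, so it suffices to find a critical value of $\kappa$ that varies with $c$. If $d$ is even, then $\kappa=(2c+(c^2-1)s^{-m})^2$ has the critical value $4c^2$ at $s=\infty$. If $d$ is odd, the roots of
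$$dG-2sG'=2cs^m-(d-2)s+dc^2$$
are critical points of $\kappa$. As $c\to0$, one root satisfies $s\sim dc^2/(d-2)$. The corresponding critical value is $\kappa=4G'(s)^2s^{2-d}/d^2$, which is finite and tends to infinity.

\smallskip
By (iii) and $(*)$, the geometric generic member of the family $X_c$ does not have maximal Picard number. By Theorem \ref{andre}, the same is true for some $c\in\Qbar$ outside any given finite set. By (i), (ii) and the variant, there are therefore infinitely many $c\in\Qbar$ for which $Y_c$ is smooth and $I(Y_c)$ has infinite dimension. \qed

\subsection{Horikawa Surfaces}\label{sechor}

Let $n\ge3$ and put
$$F(t,u)=(u-1)\,G(t,u)+H(t)^2,$$
where $G$ is a general polynomial of bidegree $(2n,2)$ and $H$ is a general polynomial of degree $n$. By Bertini's theorem, $F(t,x^2)=0$ is a smooth curve of bidegree $(2n,6)$ in $\P^1\times\P^1$. The double cover
$$Y:\quad y^2=F(t,x^2)$$
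has ample canonical bundle, $p_g=2n-2$ and $K^2=4n-8$.

\medskip\noindent
{\bf Proof of Theorem \ref{hor}:} The group $(\Z/2)^2$ acts on $Y$ by changing the signs of $x$ and $y$. The quotients by its three involutions are $\P^1\times\P^1$ and, birationally, the elliptic surfaces
$$X_1:\ y^2=F(t,u),\qquad X_2:\ v^2=u\,F(t,u),$$
where $u=x^2$ and $v=xy$. Every character of the group is trivial on some involution. So $H^2(Y,\Q)$ is spanned by divisor classes and pullbacks from $X_1$ and $X_2$.

Take $u=\infty$ as zero section of $X_1$ and $u=0$ as zero section of $X_2$. Both surfaces also have the section $(1,H(t))$. At two given values of $t$ we can prescribe the cubic $F(t,\cdot)$ and the square root $H(t)$ of $F(t,1)$ arbitrarily. So for general $G$ and $H$, both $j$-invariants are nonconstant and neither section has order at most $12$. Both sections then have infinite order, and the variant applies. \qed

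\section{Further Remarks}

M\"uller-Stach \cite[\S 7]{MS} asked whether a certain explicit cycle $Z=Z_1\otimes f_1+Z_2\otimes f_2$ is indecomposable on the Shioda quintic
$$X:\quad x_0x_1^4+x_1x_2^4+x_2x_0^4+x_3^5=0 .$$
Here $Z_1$ and $Z_2$ are the plane sections $x_3=0$ and $x_0=0$, and the $f_i$ have divisors supported at $(0:1:0:0)$ and $(0:0:1:0)$. The answer is negative.

\begin{proposition}
The class of $Z$ in $I(X)$ is zero.
\end{proposition}

\prf Forgetting $x_3$ defines a Galois cover $\nu:X\to\P^2$ with group $\mu_5$. This group preserves both curves and fixes both points, and each curve has a single branch at each of the two points. So the group changes the $f_i$ only by constant factors, and it fixes the class of $Z$ in $I(X)$. Hence $5Z=\nu^*\nu_*Z$ in $I(X)$. This is zero because $I(\P^2)=0$. \qed

Several problems remain open. The main theorem says nothing about the size of $I(X)$ when the Picard number is maximal, since then $T^{1,1}(X)=0$. The cycles $Z_{t,s}$ still exist in that case.

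\medskip\noindent
{\bf Question:} Do the classes $Z_{t,s}$ span a space of infinite dimension whenever $p_g(X)>0$?

\medskip
The method needs a rational multisection of infinite order. By a theorem of Ulmer \cite{Ul}, a very general Jacobian elliptic surface over $\P^1$ with $p_g\ge2$ has none. The method also needs fibres of genus one, because torsion on a fibre of genus $g$ imposes $g$ conditions on a base of dimension one. So the Hodge-$\cD$-conjecture for arbitrary surfaces over $\Qbar$ remains open. Finally, all our results are lower bounds, and they do not address the conjecture, recalled in \cite{MS}, that $I(X)$ is always countable.

\end{document}
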